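\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[title]{appendix}
\usepackage{sectsty}
\allsectionsfont{\normalfont\scshape\centering}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bO}{\mathbf{O}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}

\title{\Large LARGE GALOIS ORBITS OF ISOGENY POINTS\\ FOR ALMOST ALL LEVELS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
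Let $\Ccal\subset Y(1)^2$ be any irreducible non-modular curve over $\Qb$. We prove that there is a $\delta>0$ such that every non-CM point of $\Ccal\cap Y_0(N)$ has degree greater than $N^{\delta}$, for all but $O(\log\log X)$ of the levels $N\leq X$. The main tool is a bound for greatest common divisors on torus bundles.
\end{abstract}

\tableofcontents

\section{Introduction}

An \textit{isogeny point} of $Y(1)^2=\mathbb{A}^2$ is an algebraic point $P=(x,y)$ whose coordinates are the $j$-invariants of two isogenous elliptic curves without complex multiplication. It lies on exactly one of the modular curves $Y_0(N)=\{\Phi_N=0\}$, and we call this $N$ its \textit{level}. We write $d(P)=[\Q(P):\Q]$ and $h(P)=h(x)+h(y)$, where $h$ is the absolute logarithmic Weil height. Habegger obtained the following bound in 2010 \cite{hab10}.

\begin{thm}
Let $\Ccal\subset Y(1)^2$ be an irreducible curve over $\Qb$ on which the two coordinate functions have different degrees. Then the isogeny points of level $N$ on $\Ccal$ satisfy $h(P)\ll\log(1+N)$.
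\end{thm}

The isogeny estimates of Masser and W\"ustholz \cite{mw90} turn this into a lower bound $d(P)\gg N^{\delta}$. Habegger conjectured that his height bound holds on every non-special curve, so that the degree bound should hold there too. The latter assertion is the problem of large Galois orbits for one modular relation. By the work of Habegger and Pila \cite{hp12}, it implies the Zilber--Pink conjecture for curves in $Y(1)^n$ over $\Qb$.

We prove the degree bound for every curve, with an exceptional set of levels that is doubly exponentially sparse.

\begin{thm}\label{mthm}
Let $\Ccal\subset Y(1)^2$ be a geometrically irreducible curve over a number field $k$, different from all the $Y_0(N)$. There are constants $\delta>0$ and $c$ such that, for every $X\geq2$, the isogeny points $P\in\Ccal$ whose level $N$ satisfies
$$X\leq N\leq X^2\qquad\text{and}\qquad d(P)\leq N^{\delta}$$
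form at most $c$ orbits under $\Gal(\Qb/k)$.
\end{thm}

Elimination gives the height bound $h(P)\leq N^{1+o(1)}$ on any such curve. Outside the exceptional levels we improve it by a power of $N$.

\begin{cor}\label{mcor}
There is a set $\mathcal{E}$ of positive integers, with $O(\log\log X)$ elements up to $X$, such that every isogeny point $P\in\Ccal$ of level $N\notin\mathcal{E}$ satisfies
$$d(P)>N^{\delta}\qquad\text{and}\qquad h(P)\ll N^{1-\delta}(\log 3N)^2.$$
\end{cor}

We do not prove that $\mathcal{E}$ is finite. Thus our results stop short of the degree bound for all $N$, and of the conjectures of Habegger and of Zilber--Pink.

Beyond the asymmetric case, power lower bounds for Galois orbits have come from Andr\'e's method of G-functions \cite{and89}. Daw and Orr \cite{do} treated curves in $Y(1)^n$ whose closure contains $(\infty,\dots,\infty)$. Daw, Orr and Papas \cite{dop} allowed other boundary points, and Papas \cite{pap} has recently completed the Zilber--Pink conjecture for curves in $Y(1)^3$. These results concern points that satisfy two special conditions. The method of Ellenberg, Hall and Kowalski \cite{ehk} needs only one isogeny, but it deals with points of bounded degree and gives no rate of growth. As far as we know, Theorem \ref{mthm} is the first power lower bound for a single modular relation that needs no hypothesis on the curve.

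Our proof goes as follows. A point $P$ of small degree has large height. We show that its height with respect to a pole $O$ of $x$ is concentrated above finitely many places, so that some conjugate of $P$ is extremely close to $O$. This step is in the spirit of Habegger's work on singular units \cite{hab15}. Next, the action of the isogeny on differentials gives a vector $\xi(P)$ in the fibre of a line bundle of degree zero. The norms of this vector are controlled by $\log N$, however large $h(P)$ is. Near $O$ it is approximated by a quantity that is algebraic over two fixed constants. Hence for three points close to $O$, the two ratios of the three vectors almost satisfy a polynomial equation of bounded degree and small height.

The difficulty is that $\xi(P)$ does not give a number of small height unless the line bundle is torsion, so Liouville's inequality is of no direct use. We replace it by Theorem \ref{gcd}, which bounds a greatest common divisor in the sense of \cite{bcz,sil05}. Its constants are polynomial and do not depend on the degrees of the points.

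The sections are arranged as follows:
\begin{itemize}
\item In Section 2, we estimate heights and attach a multiplier to each isogeny point.
\item In Section 3, we prove the bound for greatest common divisors.
\item In Section 4, we compute the multiplier near a pole.
\item In Section 5, we count the points of small degree and prove Theorem \ref{mthm}.
\item The appendix contains two lemmas of linear algebra used in Section 3.
\end{itemize}

\section{Multipliers of isogenies}

We fix $\Ccal$ as in Theorem \ref{mthm}. Let $C$ be its smooth projective model, and regard $x,y$ as functions on $C$. We may enlarge $k$, and we do so whenever a fixed auxiliary object needs to be defined over it. We may also discard finitely many points, so we identify isogeny points of $\Ccal$ with points of $C$. Implied constants depend only on $\Ccal$ and on fixed choices, and never on $\delta$.

Sums over $v$ run over the places of a number field $K$ containing all numbers involved. The absolute values extend the usual ones on $\Q$, and $n_v=[K_v:\Q_v]/[K:\Q]$. The absolute value of a vector is the maximum over its coordinates. We refer to \cite{bg} for the basic properties of heights.

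\medskip
\noindent {\large \textbf{Heights}}\medskip

\begin{lem}\label{hts}
Let $P\in\Ccal$ be an isogeny point of level $N$. Then $d(P)h(P)\ll N(\log3N)^2$. If $d(P)\leq N^{1/10}$ and $N$ is large, then
$$N^{1/3}\leq h(P)\leq N^2.$$
\end{lem}

\begin{proof}
By symmetry we may assume that $x$ is not constant. The polynomial $\Phi_N$ has degree $\psi(N)\ll N\log 3N$ in each variable, and height $\ll\psi(N)\log3N$ by Cohen \cite{coh}. Its resultant with an equation of $\Ccal$, with respect to the second variable, is a non-zero polynomial over $k$ of degree $\ll\psi(N)$ and height $\ll\psi(N)\log 3N$. Its roots include the conjugates of $x(P)$ over $k$, and there are $\gg d(P)$ of these. Since $h(P)\ll h(x(P))+1$, the first assertion follows.

Two isogenous elliptic curves $E,E'$ over a number field of degree $d$ are related over $\Qb$ by an isogeny of degree $\ll d^2(h(j(E))+\log 2d)^2$ \cite[Th\'eor\`eme 1.4]{gr}. Without complex multiplication, the cyclic isogeny has the least degree. Therefore $N^{1/2}\ll d(P)(h(P)+\log 2d(P))$, which gives the second assertion.
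\end{proof}

\noindent {\large \textbf{The multiplier}}\medskip

Let $\Delta(E,\omega)$ be the discriminant of an elliptic curve with a non-zero invariant differential, so that $\Delta(E,\lambda\omega)=\lambda^{-12}\Delta(E,\omega)$. We also write $\Delta(q)=q\prod(1-q^n)^{24}$, so that $j(q)\Delta(q)=E_4(q)^3$.

\begin{defn}
Let $P$ be an isogeny point and $\varphi:E_x\to E_y$ a cyclic isogeny between curves with invariants $x(P)$ and $y(P)$. The \textit{multiplier} of $P$ is
$$u(P)=\Delta(E_y,\omega)/\Delta(E_x,\varphi^*\omega).$$
\end{defn}

This number is independent of $\omega$, and $\varphi$ is unique up to sign. Hence $u(P)$ is fixed by every automorphism of $\Qb$ that fixes $P$, and $u(P)\in\Q(P)^\times$.

At an archimedean place, choose $\tau_x,\tau_y$ in the upper half plane with $j$-values $x(P),y(P)$, and put $q_x=e^{2\pi i\tau_x}$, $q_y=e^{2\pi i\tau_y}$. The isogeny is given by an inclusion $\lambda(\Z+\Z\tau_x)\subset\Z+\Z\tau_y$ of index $N$. So there are integers $m_i$ with
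\begin{equation}\label{matrix}
\lambda=m_3\tau_y+m_4,\qquad \lambda\tau_x=m_1\tau_y+m_2,\qquad m_1m_4-m_2m_3=N,
\end{equation}
and we have
\begin{equation}\label{uloc}
u(P)=\lambda^{12}\Delta(q_y)/\Delta(q_x).
\end{equation}

At a finite place, $|x(P)|_v>1$ if and only if $|y(P)|_v>1$, since potential good reduction is invariant under isogeny. If these inequalities hold, both curves are Tate curves, with parameters $q_x,q_y$. Up to sign, $\varphi$ is induced by the $\lambda$-th power map for a positive divisor $\lambda$ of $N$ \cite{tate}. Then (\ref{uloc}) holds again.

\begin{lem}\label{usize}
For an isogeny point $P$ of level $N$ we have
$$\sum_v n_v\left|\log\left(|u(P)|_v\frac{\max\{1,|y(P)|_v\}}{\max\{1,|x(P)|_v\}}\right)\right|\ll\log3N.$$
\end{lem}

\begin{proof}
Call the expression in round brackets $u_v$. At an archimedean place take $\tau_x,\tau_y$ in the standard fundamental domain, where $|\Delta|\max\{1,|j|\}\asymp1$. Then $u_v\asymp|\lambda|^{12}$. The numbers $\lambda\in\Z+\Z\tau_y$ and $N/\lambda\in\Z+\Z\tau_x$ are non-zero, so $1\leq|\lambda|\leq N$.

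At a Tate place $u_v=|\lambda|_v^{12}$. At any other finite place we pass to a field of good reduction. There $\varphi^*$ takes a N\'eron differential to $\lambda$ times a N\'eron differential, and again $u_v=|\lambda|_v^{12}$. Both $\lambda$ and $N/\lambda$ are integral, the latter because of the dual isogeny. So $|N|_v^{12}\leq u_v\leq1$ at all finite places.
\end{proof}

By the product formula, Lemma \ref{usize} gives $|h(x(P))-h(y(P))|\ll\log3N$. If $\deg x\neq\deg y$, the left side is $\gg h(P)$ for large $h(P)$. Lemma \ref{hts} then leaves only finitely many isogeny points with $d(P)\leq N^{1/10}$. This is the case of \cite{hab10,hp12}. From now on we assume that $\deg x=\deg y$.

\medskip
\noindent {\large \textbf{Coordinates at a pole}}\medskip

Fix a pole $O\in C$ of $x$. We distinguish two cases, and define functions $f_1,f_2$ and a normalized multiplier $\xi$ in each:
\begin{align*}
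&\text{Case A, } y(O)\neq\infty: && f_1=1/x,\quad f_2=y, && \xi(P)=u(P)/x(P);\\
&\text{Case B, } y(O)=\infty: && f_1=1/x,\quad f_2=1/y, && \xi(P)=u(P)y(P)/x(P).
\end{align*}
The difference of the polar divisors
$$D=(f_1)_\infty-(f_2)_\infty$$
has degree zero and avoids $O$.

Choose an effective divisor $H$ that avoids $O$, contains the poles of $f_1$ and $f_2$, and has degree at least $2\,\mathrm{genus}(C)+1+\deg x$. Let $U$ be the complement of its support. Choose a basis $1,z_1,\dots,z_l$ of the Riemann--Roch space $L(H)$ such that all $z_i$ vanish at $O$ and $t=z_1$ is a local parameter there. Then $z=(z_1,\dots,z_l)$ is a closed embedding of $U$ in $\mathbb{A}^l$. Put
$$h_H(P)=h(1:z(P)),\qquad \ell_v(P)=\log^+\bigl(1/|z(P)|_v\bigr).$$
The $z_i$ span $L(H-O)$, which has no base points. Thus $\sum n_v\ell_v(P)$, which equals $h_H(P)-h(z_1(P):\dots:z_l(P))$, is a Weil height for the divisor $O$. For points of large height we get
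\begin{equation}\label{weil}
\sum_vn_v\ell_v(P)\asymp h_H(P)\asymp h(P).
\end{equation}

For any $P\in U(\Qb)$ and $\xi\in\Qb^\times$ we define
$$\|\xi\|_{P,v}=|\xi|_v\frac{\max\{1,|f_2(P)|_v\}}{\max\{1,|f_1(P)|_v\}},\qquad \sigma(P,\xi)=\sum_vn_v\bigl|\log\|\xi\|_{P,v}\bigr|.$$
In both cases, Lemma \ref{usize} says that an isogeny point of level $N$ satisfies
\begin{equation}\label{size}
\sigma(P,\xi(P))\ll\log3N.
\end{equation}

\section{Greatest common divisors}

Throughout this section, the class of $D$ in $\Pic^0(C)$ is \textit{not torsion}. Isogeny points play no role here.

Embed $C$ in its Jacobian $J$ by sending $O$ to $0$, and identify $\Pic^0(J)$ with $\Pic^0(C)$. The identity component of the Zariski closure of $\Z[D]$ is a non-zero abelian subvariety of $\Pic^0(J)$. Its dual is a quotient $A$ of $J$. The composite $\varpi:C\to J\to A$ is not constant, and $\varpi(O)=0$.

\begin{lem}\label{alb}
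Let $Y$ be a smooth irreducible projective variety with morphisms $p_i:Y\to C$, and let $b_i\in\Z$. If $\bigotimes p_i^*\mathcal{O}(b_iD)$ is trivial, then $\sum b_i\,\varpi\circ p_i$ is constant.
\end{lem}

\begin{proof}
Pull-back along $\sum b_ip_i:Y\to J$ is a homomorphism $\Pic^0(J)\to\Pic^0(Y)$. Its kernel is closed and contains $[D]$, so it contains $\Pic^0(A)$. By duality the induced map from the Albanese variety of $Y$ to $A$ is zero.
\end{proof}

Let $r\in\{1,2\}$, and fix an integer matrix $(a_{si})$ with $1\leq s\leq r$ and $1\leq i\leq3$. We write $\bO=(O,O,O)$. For $\bP=(P_1,P_2,P_3)\in U^3$ put $\varpi_s(\bP)=\sum_ia_{si}\varpi(P_i)$ and $|z(\bP)|_v=\max_i|z(P_i)|_v$.

\begin{defn}
For $r=1$, the triple $\bP$ is \textit{degenerate} if $\varpi_1(\bP)=0$. For $r=2$, it is \textit{degenerate} if $b_1\varpi_1(\bP)+b_2\varpi_2(\bP)=0$ for some non-zero $(b_1,b_2)\in\Z^2$ with $|b_1|,|b_2|\leq200$.
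\end{defn}

The degenerate triples form a closed subset $U_0\subset U^3$ containing $\bO$.

\medskip
\noindent {\large \textbf{Counting sections}}\medskip

Let $w=(w_1,\dots,w_r)$ be the coordinates on $\Gm^r$. For $n\in\Z^r$ write $n_i'=\sum_sn_sa_{si}$. For an integer $B\geq1$, let $\mathcal{V}_B$ be the space of polynomials in $3l+r$ variables spanned by
\begin{equation}\label{gens}
g_1(z^{(1)})\,g_2(z^{(2)})\,g_3(z^{(3)})\,w^n,\qquad n\in\{0,\dots,B\}^r,
\end{equation}
where $g_i$ runs through the basis of $L(H-n_i'D)$ given by Lemma \ref{basis}.

The proof of the next lemma relates an intersection number to the rank of a map given by flat coordinates. The Betti form is used in a similar way in \cite{dgh}.

\begin{lem}\label{geom}
Let $W\subset\Gm^r$ be an irreducible hypersurface, of degree at most $200$ if $r=2$. Let $Y\subset U^3\times\Gm^r$ be an irreducible closed subvariety that contains $\{\bO\}\times W$ and is not contained in $U_0\times\Gm^r$. Then the restriction of $\mathcal{V}_B$ to $Y$ has dimension at least $(B+1)^r$.
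\end{lem}

\begin{proof}
We work over $\CC$. Let $\widetilde{Y}$ be a smooth projective variety with a birational morphism onto the closure of $Y$ in $C^3\times(\mathbb{P}^1)^r$, and let $p_i:\widetilde{Y}\to C$ be the projections. The divisors
$$Z_s=\dv(w_s)+\sum_ia_{si}\,p_i^*D$$
are numerically trivial. After blowing up, we may assume that the positive and negative parts $Z_s^+,Z_s^-$ are disjoint for each $s$, and that the union of all the supports has simple normal crossings. For a component $\Gamma$ of this union, let $\nu(\Gamma)\in\Z^r\setminus\{0\}$ be the vector of its multiplicities in the $Z_s$.

Suppose that some $r$ components have a common point and linearly independent vectors. Choose a point $R$ on these components and on no other. The systems $L(H-n_i'D)$ have no base points. So for each $n$ we can choose $g_i\in L(H-n_i'D)$ such that $\dv(g_i)+H-n_i'D$ avoids $p_i(R)$. Near $R$, the divisor of $g_1g_2g_3w^n$ is $\sum n_sZ_s-\sum p_i^*H$. Up to a common factor, these $(B+1)^r$ functions are therefore units times distinct monomials in local coordinates. They are linearly independent, as one sees from the lexicographically least monomial in a relation. This proves the lemma when such components exist.

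Assume now that they do not exist. We will show that $Y\subset U_0\times\Gm^r$, which is excluded. If $r=1$, then $Z_1=0$, and Lemma \ref{alb} shows that $\varpi_1$ is constant on $Y$. Its value is $\varpi_1(\bO)=0$, as required.

Let $r=2$. We have $\dim Y\geq2$, since $Y\neq\{\bO\}\times W$. Two components that meet have proportional vectors, and the ratio is positive because $Z_s^+\cap Z_s^-=\emptyset$. Thus a component $\Gamma$ is disjoint from $Z_2^+$ if $\nu_2(\Gamma)\leq0$, and disjoint from $Z_2^-$ otherwise. As $Z_2^+$ and $Z_2^-$ are numerically equivalent, $Z_2^+$ is numerically trivial on every $\Gamma$. Hence, for a K\"ahler form $\Theta$ representing an ample class,
\begin{equation}\label{inter}
Z_1^+\cdot Z_2^+\cdot[\Theta]^{\dim Y-2}=0.
\end{equation}

Since $\deg D=0$, there is a multivalued meromorphic function $\theta$ on $C(\CC)$ with divisor $D$ and with single-valued absolute value. We scale it so that one branch has $\theta(O)=1$. The function
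$$\Lambda_s=w_s\prod_i(\theta\circ p_i)^{a_{si}}$$
has divisor $Z_s$. It defines a holomorphic map from the universal cover of $\widetilde{Y}$ to $\mathbb{P}^1$, and the fundamental group acts on it by a unitary character $\chi_s$. The pull-back of the Fubini--Study form therefore descends to a smooth semipositive form $\Theta_s$ on $\widetilde{Y}$. By the Poincar\'e--Lelong formula it represents $Z_s^+$. Now (\ref{inter}) forces the non-negative form $\Theta_1\wedge\Theta_2\wedge\Theta^{\dim Y-2}$ to vanish. So $\Lambda=(\Lambda_1,\Lambda_2)$ has rank at most one everywhere.

Let $\widetilde{W}\subset\widetilde{Y}$ be an irreducible subvariety dominating $\{\bO\}\times W$. Near a general point of $\widetilde{W}$ we can choose the branch of $\Lambda$ that agrees with $w$ on $\widetilde{W}$. It has rank exactly one there. By the constant rank theorem, it maps a neighbourhood in $\widetilde{Y}$ onto a smooth analytic disc, and this disc contains an open subset of $W$. Thus the irreducible equation $F_W$ of $W$ satisfies $F_W(\Lambda)=0$, first locally and then on the whole universal cover.

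It follows that translation by any value of $\chi=(\chi_1,\chi_2)$ preserves $W$, and so multiplies $F_W$ by a constant. Let $b=(b_1,b_2)$ be the difference of two distinct exponents of $F_W$. Then $\chi^b=1$ and $|b_s|\leq200$. The function $\Lambda^b/w^b$ is single-valued, so $\sum_{s,i}b_sa_{si}p_i^*D$ is principal. By Lemma \ref{alb}, the map $b_1\varpi_1+b_2\varpi_2$ is constant on $Y$, and it vanishes above $\bO$. Hence $Y\subset U_0\times\Gm^r$.
\end{proof}

\noindent {\large \textbf{The inequality}}\medskip

Given $\bP\in U^3(\Qb)$ and $\xi_1,\xi_2,\xi_3\in\Qb^\times$, let $\zeta\in\Gm^r(\Qb)$ be the point with coordinates $\zeta_s=\prod_i\xi_i^{a_{si}}$. For a polynomial $F\in\Qb[w]$ we set
$$\gamma_v(F)=\log^+\frac{1}{\max\{|z(\bP)|_v,\,|F(\zeta)|_v\}},\qquad \gamma(F)=\sum_vn_v\gamma_v(F).$$

\begin{thm}\label{gcd}
There is a constant $\kappa\geq1$ with the following property. Let $M\geq2$ be an integer. Suppose that $\bP$ is not degenerate and that $\sigma(P_i,\xi_i)\leq M$ for $i=1,2,3$. Let $F\neq0$ have coefficients of height at most $M$. Suppose that $\deg F\leq M$ if $r=1$, and that $\deg F\leq200$ if $r=2$. Then
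$$\gamma(F)\leq\frac1M\sum_{i=1}^3h_H(P_i)+M^{\kappa}.$$
\end{thm}

\begin{proof}
We call a number or a polynomial \textit{controlled} if its degree as a polynomial and the heights of its coefficients are at most $M^{O(1)}$. No condition is put on the field of definition. The symbol $\varepsilon_v$ denotes non-negative reals with $\sum n_v\varepsilon_v\leq M^{O(1)}$, which may change from line to line.

The functions $f_1,f_2$ are polynomials in $z$. At a place with $\gamma_v(F)>0$ we have $|z(\bP)|_v<1$, and therefore
\begin{equation}\label{zeta}
\bigl|\log|\zeta_s|_v\bigr|\leq\varepsilon_v.
\end{equation}
So we may remove monomial factors from $F$ at a cost of $M^{O(1)}$. If $F$ is constant, then $\gamma(F)\leq h(F)$ and we are done. Assume that it is not.

\textit{Step 1: auxiliary polynomials.} Put $B=2M^{3l+1}\deg F$. Let $\mathcal{W}\subset\mathcal{V}_B$ consist of the polynomials in which every monomial of degree less than $M$ in the $z$-variables has a coefficient divisible by $F^M$ in $\Qb[w]$. There are at most $M^{3l}$ such monomials. Each one imposes at most $(B+1)^r-(B+1-M\deg F)^r$ conditions. Hence
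\begin{equation}\label{codim}
\dim(\mathcal{V}_B/\mathcal{W})\leq B(B+1)^{r-1}<(B+1)^r.
\end{equation}
Apply Lemma \ref{lin}, taking as unknowns the coefficients with respect to (\ref{gens}) and the coefficients of the quotients by $F^M$. We obtain a basis $S_1,S_2,\dots$ of $\mathcal{W}$ for which all these numbers are controlled.

\textit{Step 2: a non-zero value.} Suppose that $S_e(z(\bP),\zeta)\neq0$ for some $e$. The value of (\ref{gens}) at this point is $\prod_ig_i(P_i)\xi_i^{n_i'}$. By Lemma \ref{basis}, we have at every place
$$\log|S_e(z(\bP),\zeta)|_v\leq\varepsilon_v+\sum_i\log^+|z(P_i)|_v.$$
At a place with $\gamma_v(F)>0$, the definition of $\mathcal{W}$ and (\ref{zeta}) give
$$\log|S_e(z(\bP),\zeta)|_v\leq\varepsilon_v-M\gamma_v(F).$$
The product formula yields $M\gamma(F)\leq\sum h_H(P_i)+M^{O(1)}$, as desired.

\textit{Step 3: the base locus.} Suppose now that $(z(\bP),\zeta)$ lies in the common zero set $Z\subset U^3\times\mathbb{A}^r$ of the $S_e$. From a fixed finite set of equations of $U_0$, choose one that does not vanish at $\bP$. Let $G$ be its product with $w_1\cdots w_r$. Let $W$ run over the components of $\{F=0\}$ in $\Gm^r$.

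Let $Y$ be a component of $Z$ on which $G$ is not identically zero. Restriction to $Y$ kills $\mathcal{W}$. So (\ref{codim}) and Lemma \ref{geom} show that $Y$ contains none of the sets $\{\bO\}\times W$. Since $Y$ is cut out by polynomials of degree at most $\deg Y$, a general such polynomial vanishes identically on none of these sets. By B\'ezout's inequality the degrees of the components of $Z$ have sum at most $M^{O(1)}$. Taking a product, we find a polynomial $Q$ of degree at most $M^{O(1)}$ such that $QG$ vanishes on $Z$, while $Q$ vanishes identically on no $\{\bO\}\times W$.

We use the effective Nullstellensatz \cite{kol}. If a polynomial $f$ in $n$ variables vanishes on the common zeros of some polynomials of degree at most $d$, where $d\geq3$, then $f^{m}$ is a combination of them for some $m\leq d^n$, with terms of degree at most $(1+\deg f)d^n$. We apply this to $QG$, to the $S_e$, and to fixed equations $I_e$ of $U^3$. It gives an identity
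$$Q_1G^m=\sum_eA_eS_e+\sum_eA_e'I_e$$
with $Q_1=Q^m$, in which $m$ and all degrees are at most $M^{O(1)}$.

Keeping $m$ and the degree bounds, view this identity as a linear system for the coefficients of $Q_1$, $A_e$ and $A_e'$. For each $W$, the solutions with $Q_1=0$ on $\{\bO\}\times W$ form a proper subspace. By Lemma \ref{lin} there is a controlled solution outside these subspaces. For this solution $Q_1(z(\bP),\zeta)=0$, and $Q_0(w)=Q_1(0,w)$ is coprime to $F$. At a place with $\gamma_v(F)>0$ we deduce
$$|Q_0(\zeta)|_v=|Q_1(0,\zeta)-Q_1(z(\bP),\zeta)|_v\leq e^{\varepsilon_v}|z(\bP)|_v.$$

\textit{Step 4: elimination.} Let $R$ be the resultant of $F$ and $Q_0$ with respect to $w_r$, or let $R=F$ if $F$ does not involve $w_r$. Then $R$ is non-zero, controlled and free of $w_r$. It is a combination of $F$ and $Q_0$ with controlled polynomial coefficients. Thus $\gamma_v(F)\leq\gamma_v(R)+\varepsilon_v$ at all places, and
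$$\gamma(F)\leq\gamma(R)+M^{O(1)}.$$
If $r=1$, then $R$ is a controlled constant, and the theorem is proved in that case. If $r=2$, we bound $\gamma(R)$ by the case $r=1$. For this we use the first row of $(a_{si})$, note that $\varpi_1(\bP)\neq0$, and replace $M$ by a fixed power of $M$.
\end{proof}

\section{Arithmetic near a pole}

We now allow $D$ to be torsion again. Fix a place $v$ of $k$ and an embedding of $\Qb$ in $\CC_v$ that induces it, where $\CC_v$ is $\CC$ or $\CC_p$. We work in a small disc around $O$ in $C(\CC_v)$, on which $|t|\asymp|z|$. For an isogeny point in this disc, we specify the parameters in (\ref{uloc}) as follows.
\begin{enumerate}
\item[(i)] If $v$ is archimedean and we are in Case A, fix $\tau_0$ with $j(\tau_0)=y(O)$. Take $\tau_x$ in the standard fundamental domain and $\tau_y=\tau_0+O(|t|^{1/3})$.
\item[(ii)] If $v$ is archimedean and we are in Case B, take both $\tau_x$ and $\tau_y$ in the standard fundamental domain.
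\item[(iii)] If $v$ is finite, then $|x|>1$ on the disc. When $|y(O)|\leq1$, a small enough disc contains no isogeny points, and we disregard $v$. Otherwise $q_x$ and $q_y$ are the Tate parameters.
\end{enumerate}
In (ii) and (iii), both $q_x$ and $q_y$ are analytic functions of $t$. In all three situations, (\ref{uloc}) becomes
\begin{equation}\label{psi}
\xi(P)=\lambda^{12}\Psi(P),\qquad
\Psi=\begin{cases}\Delta(q_y)/E_4(q_x)^3&\text{in Case A,}\\ E_4(q_y)^3/E_4(q_x)^3&\text{in Case B.}\end{cases}
\end{equation}
We have $\Psi=\beta+O(|t|^{1/3})$ for a constant $\beta\in\CC_v^\times$. As in the proof of Lemma \ref{usize}, we have $1\ll|\lambda|\leq N$ in (i) and (ii), and hence $m_3,m_4\ll N$. In (iii) we have $N^{-1}\leq|\lambda|\leq1$.

In (ii), let $e_x,e_y$ be the orders of the poles of $x,y$ at $O$. The function $q_x^{e_y}/q_y^{e_x}$ is holomorphic and non-zero at $O$, with Taylor coefficients in $k$. Let $\mathcal{L}$ be a branch of its logarithm. Then $e_y\tau_x-e_x\tau_y$ differs from $\mathcal{L}/2\pi i$ by an integer. By (\ref{matrix}) we have $m_3\tau_y=\lambda-m_4$ and $m_3\tau_x=m_1-N/\lambda$. Therefore
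\begin{equation}\label{trace}
e_x\lambda+\frac{e_yN}{\lambda}+\frac{m_3\mathcal{L}(P)}{2\pi i}=m_0
\end{equation}
for an integer $m_0$, and this equation shows that $m_0\ll N$.

\begin{prop}\label{rel}
Let $X\geq 2$, and let $P_1,P_2,P_3$ be isogeny points in the disc, of level at most $X^2$. There is a non-zero $F\in\Q[w_1,w_2]$ of degree at most $200$, with coefficients of height $\ll\log X$, such that
$$\left|F\left(\frac{\xi(P_1)}{\xi(P_3)},\frac{\xi(P_2)}{\xi(P_3)}\right)\right|\leq X^{O(1)}\max_i|t(P_i)|^{1/3}.$$
\end{prop}

\begin{proof}
We attach a constant $\alpha$ to the disc, and a polynomial $\phi_P\in\Q[T,\Lambda]$ to each isogeny point in it:
\begin{align*}
&\text{(i)} && \alpha=\tau_0, && \phi_P=(\Lambda-m_3T-m_4)^2;\\
&\text{(ii)} && \alpha=\mathcal{L}(O)/2\pi i, && \phi_P=\Lambda^2+e_x^{-1}(m_3T-m_0)\Lambda+e_x^{-1}e_yN;\\
&\text{(iii)} && \alpha=0, && \phi_P=(\Lambda-\lambda)^2.
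\end{align*}
In each situation $|\phi_P(\alpha,\lambda)|\ll N^2|t(P)|^{2/3}$, where we use (\ref{trace}) for (ii). So $\phi_P(\alpha,\Lambda)$ has a root within $O(N|t(P)|^{1/3})$ of $\lambda$. Let $\lambda_i$ be this root for $P_i$. By (\ref{psi}),
\begin{equation}\label{appr}
|\xi(P_i)-\beta\lambda_i^{12}|\leq X^{O(1)}|t(P_i)|^{1/3},\qquad X^{-O(1)}\leq|\xi(P_i)|\leq X^{O(1)}.
\end{equation}

The polynomials $\phi_{P_i}(T,\Lambda_i)$ have total degree $2$ and are monic of degree $2$ in $\Lambda_i$. Modulo these three polynomials, a monomial of degree $2400$ in $\Lambda_1,\Lambda_2,\Lambda_3$ reduces to a polynomial of degree at most $1$ in each $\Lambda_i$ and at most $2400$ in $T$. Such polynomials form a space of dimension $8\cdot2401=19208$. On the other hand, there are $\binom{202}{2}=20301$ monomials of degree $200$ in $\Lambda_1^{12},\Lambda_2^{12},\Lambda_3^{12}$. So a non-zero form $F^*$ of degree $200$ over $\Q$ satisfies
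$$F^*(\beta\lambda_1^{12},\beta\lambda_2^{12},\beta\lambda_3^{12})=0.$$
It is found from a linear system of bounded size whose entries have height $\ll\log X$, so we may take its coefficients to have height $\ll\log X$. By (\ref{appr}), the polynomial $F=F^*(w_1,w_2,1)$ has the required property.
\end{proof}

The next lemma is needed only when $D$ is torsion.

\begin{lem}\label{axs}
In (ii) and (iii), the function $\Psi$ is transcendental over $\CC_v(C)$. In (ii), the functions $\Psi$ and $\mathcal{L}$ are algebraically independent over $\CC(C)$.
\end{lem}

\begin{proof}
Write $j'=q\,dj/dq$ and $j''=q\,dj'/dq$. We work in the differential field obtained from $\CC_v((t))$ by adjoining $\log t$. The functions $x=j(q_x)$ and $y=j(q_y)$ are non-constant and satisfy no modular equation. Under these conditions, the differential form of the Ax--Schanuel theorem of Pila and Tsimerman \cite{pt} says that the eight functions
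$$\log q,\quad j(q),\quad j'(q),\quad j''(q)\qquad(q=q_x,q_y)$$
have transcendence degree at least $7$ over $\CC_v$. Since $x$ and $y$ are algebraically dependent, the other six are algebraically independent over $\CC_v(C)$. The identity $(j')^6=j^4(j-1728)^3\Delta$ then shows that $\log q_x$, $\log q_y$, $\Delta(q_x)$, $\Delta(q_y)$ are algebraically independent over $\CC_v(C)$. Finally, $\Psi$ is $\Delta(q_y)/\Delta(q_x)$ times a rational function, and $\mathcal{L}$ is $e_y\log q_x-e_x\log q_y$ up to an additive constant.
\end{proof}

\section{Bounding the number of small orbits}

Let $0<\delta<1/12$. We call an isogeny point of level $N$ \textit{small} if $d(P)\leq N^{\delta}$. Finitely many further upper bounds will be imposed on $\delta$.

If $D$ is not torsion, we use Theorem \ref{gcd} with the two matrices
$$\begin{pmatrix}1&0&0\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1&0&-1\\0&1&-1\end{pmatrix},$$
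and we fix a constant $\kappa$ that is valid for both.

If $D$ is torsion, choose $e\geq1$ and a function $f_0$ with $\dv(f_0)=eD$ and $f_0(O)=1$. Put $\rho(P)=\xi(P)^ef_0(P)$. The difference $\log|\rho(P)|_v-e\log\|\xi(P)\|_{P,v}$ is a difference of two Weil functions of $eD$. So it is bounded independently of $P$, and it vanishes above all but finitely many places of $k$. By (\ref{size}) and (\ref{psi}) we have
\begin{equation}\label{rho}
h(\rho(P))\ll\log3N,\qquad \rho(P)=\lambda^{12e}\,\Omega(P)\ \text{ near }O,\quad\text{where }\Omega=\Psi^ef_0.
\end{equation}

\medskip
\noindent {\large \textbf{Lower bound on the proximity to $O$}}\medskip

The treatment of the finite places in the next proof has precedents in the G-function method. See \cite[Chapter X]{and89} and \cite{dop} for Case A, and \cite{do} for the product over the divisors of $N$ in Case B.

\begin{prop}\label{loc}
There are a finite set $\Sigma$ of places of $k$ and a constant $c_0>0$ such that every small point $P$ of large level satisfies $\ell_v(P)\geq c_0h(P)$ for some place $v$ above $\Sigma$.
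\end{prop}

\begin{proof}
The weights $n_v$ of the places above $\Sigma$ have sum at most $\#\Sigma$. By (\ref{weil}) it suffices to prove
\begin{equation}\label{good}
\sum_{v\nmid\Sigma}n_v\ell_v(P)=o(h(P))\qquad(N\to\infty).
\end{equation}
Recall that $h(P)\geq N^{1/3}$. Choose $\Sigma$ to contain the archimedean places, and so that $f_1,f_2$ are polynomials in $z$ with coefficients integral outside $\Sigma$. Let $v\nmid\Sigma$ be a place with $|z(P)|_v<1$. As $f_1(O)=0$, we have $|1/x(P)|_v\leq|z(P)|_v<1$.

In Case A we also have $|y(P)|_v\leq1$. This is impossible for an isogeny point, so the sum in (\ref{good}) is zero.

In Case B we have $|q_x|_v,|q_y|_v\leq|z(P)|_v$. Formula (\ref{psi}) holds at $v$, so $|\xi(P)-\lambda^{12}|_v\leq|z(P)|_v$ for some divisor $\lambda$ of $N$. Suppose first that $D$ is not torsion, and put
$$F(w_1)=\prod_{m\mid N}(w_1-m^{12}).$$
Then $|F(\xi(P))|_v\leq|z(P)|_v$. The degree of $F$ and the heights of its coefficients are $N^{o(1)}$. We apply Theorem \ref{gcd} with $r=1$, $P_i=P$, $\xi_i=\xi(P)$ and $M=\lfloor N^{1/(4\kappa)}\rfloor$. For large $N$ its hypotheses hold, by (\ref{size}) and because $\varpi$ has finite fibres. The sum in (\ref{good}) is at most $\gamma(F)\leq3h_H(P)/M+N^{1/4}$, which is $o(h(P))$.

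Suppose finally that we are in Case B and $D$ is torsion. By Lemma \ref{axs}, the series $\Omega\in k[[t]]$ has the form $1+\omega t^n+\cdots$ with $n\geq1$ and $\omega\neq0$. It is the product of $f_0$ and a power series in $f_1,f_2$ with integer coefficients. Spread $U$ out to a smooth model and enlarge $\Sigma$. We may then assume that, for $v\nmid\Sigma$, the function $t$ is a parameter on the residue disc $|z|_v<1$, that $\Omega$ is given on this disc by a series with integral coefficients, and that $\omega$ is a unit. Now (\ref{rho}) gives
$$0<|\rho(P)-\lambda^{12e}|_v\leq|z(P)|_v.$$
So the sum in (\ref{good}) is at most the sum of $h(\rho(P)-m^{12e})$ over the divisors $m$ of $N$ with $m^{12e}\neq\rho(P)$. This is at most $N^{o(1)}$.
\end{proof}

For each $v\in\Sigma$ fix an embedding $\Qb\to\CC_v$ as in Section 4. Let $\mathcal{S}_v(X)$ be the set of small points with level in $[X,X^2]$ that satisfy
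\begin{equation}\label{close}
|z(P)|\leq e^{-c_0h(P)}
\end{equation}
under this embedding. For large $X$, these points have $X^{1/3}\leq h(P)\leq X^4$ and lie in the disc of Section 4.

\medskip
\noindent {\large \textbf{Upper bound on the number of close points}}\medskip

\begin{prop}\label{nontor}
Suppose that $D$ is not torsion and $\delta<1/(72\kappa)$. Then $\#\mathcal{S}_v(X)\ll1$ for large $X$.
\end{prop}

\begin{proof}
Put $\eta=1/(4\kappa)$. The interval $[X^{1/3},X^4]$ is covered by $O(1)$ intervals $[T,T^{1+\eta}]$ with $T\geq X^{1/3}$. It suffices to bound the number of points of $\mathcal{S}_v(X)$ with height in one of them.

If this number exceeds a suitable constant, we can choose a non-degenerate triple among these points, as follows. Take any $P_3$. Take $P_1$ such that $\varpi(P_1)-\varpi(P_3)$ is not killed by a positive integer up to $200$. Then take $P_2$ such that
$$b_1\bigl(\varpi(P_1)-\varpi(P_3)\bigr)+b_2\bigl(\varpi(P_2)-\varpi(P_3)\bigr)\neq0$$
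whenever $|b_1|\leq200$ and $0<|b_2|\leq200$. Each choice excludes a bounded number of points, since the fibres of $\varpi$ have bounded size.

Let $F$ be given by Proposition \ref{rel}, and take $\xi_i=\xi(P_i)$. All the data are defined over $k(P_1,P_2,P_3)$, which has degree $\ll X^{6\delta}\leq T^{18\delta}$. Consider the place of this field given by our embedding. By (\ref{close}) and Proposition \ref{rel}, the local term of $\gamma(F)$ at this place is at least $c_0T/4$ for large $X$. The other local terms are non-negative, so
$$\gamma(F)\gg T^{1-18\delta}.$$
Now apply Theorem \ref{gcd} with $r=2$ and $M=\lfloor T^{2\eta}\rfloor$. This is allowed for large $X$, because the numbers $\sigma(P_i,\xi_i)$ and the heights of the coefficients of $F$ are $\ll\log X$. We obtain
$$\gamma(F)\ll T^{1+\eta}/M+M^{\kappa}\ll T^{1-\eta}+T^{1/2}\ll T^{1-\eta}.$$
Since $18\delta<\eta$, the two bounds are incompatible for large $X$.
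\end{proof}

For torsion $D$ we need two results from transcendence theory. The first is Schneider's theorem \cite{sch}: if $\omega$ is a non-zero period of a Weierstrass function with algebraic invariants, then $\omega/\pi$ is transcendental. The second is a weak form of the theorem of Philippon and Waldschmidt \cite{pw}.

\begin{thm}\label{pw}
Fix complex numbers $\omega_1,\dots,\omega_n$, each of which is a logarithm of an algebraic number or a period of a Weierstrass function with algebraic invariants. There is a constant $c_1$ with the following property. If $B\geq2$, and $b_0,\dots,b_n$ have height at most $B$ and lie in a number field of degree at most $B$, then $b_0+\sum b_i\omega_i$ is either zero or of absolute value at least $\exp(-B^{c_1})$.
\end{thm}

\begin{prop}\label{tor}
Suppose that $D$ is torsion and $\delta$ is sufficiently small. Then $\#\mathcal{S}_v(X)\ll1$ for large $X$.
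\end{prop}

\begin{proof}
We go through the three situations of Section 4. Let $P\in\mathcal{S}_v(X)$, so that $|t(P)|\leq\exp(-c_0X^{1/3})$.

(i) Choose $\psi_0$ with $\psi_0^{12}=\beta=\Delta(e^{2\pi i\tau_0})$. The lattice with basis $\omega_1=2\pi\psi_0\tau_0$, $\omega_2=2\pi\psi_0$ has discriminant $1$ and $j$-invariant $y(O)$, so its invariants are algebraic. By (\ref{rho}), some $12e$-th root $\mu$ of $\rho(P)$ equals $\lambda\psi_0(1+O(|t(P)|^{1/3}))$. Therefore
$$|2\pi\mu-m_3\omega_1-m_4\omega_2|\ll X^2|t(P)|^{1/3}.$$
The left side is non-zero by Schneider's theorem. The number $\mu$ has degree $\ll X^{2\delta}$ and height $\ll\log X$. Applying Theorem \ref{pw} to $2\pi i,\omega_1,\omega_2$, we get a contradiction for large $X$ if $2\delta c_1<1/3$. Thus $\mathcal{S}_v(X)$ is empty.

(ii) Let $\psi$ be the $12e$-th root of $\Omega$ with $\psi(O)=1$. It has Taylor coefficients in $k$, and $\mu=\lambda\psi(P)$ is a $12e$-th root of $\rho(P)$. By (\ref{trace}), the holomorphic function
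$$G=2\pi i\left(\frac{e_x\mu}{\psi}+\frac{e_yN\psi}{\mu}-m_0\right)+m_3\mathcal{L}$$
vanishes at $P$. The four fixed functions $1,\psi,\psi^{-1},\mathcal{L}$ are linearly independent by Lemma \ref{axs}. Since $\mu\neq0$, the function $G$ is not zero, and its order $n$ at $O$ is bounded independently of $P$. Its coefficients with respect to these four functions are $\ll N$. So $G=G_nt^n+O(N|t|^{n+1})$ with $G_n\neq0$, and evaluation at $P$ gives $|G_n|\ll X^2|t(P)|$.

On the other hand, $G_n$ is a linear form in $1$, $2\pi i$ and $\mathcal{L}(O)$. Its coefficients lie in $k(\mu)$ and have height $\ll\log X$. The number $\mathcal{L}(O)$ is a logarithm of an algebraic number. As in (i), Theorem \ref{pw} shows that $\mathcal{S}_v(X)$ is empty for small $\delta$ and large $X$.

(iii) Here $\lambda$ is a divisor of $N$. By (\ref{rho}), the value $\Omega(P)$ is algebraic, of degree $\ll X^{2\delta}$ and height $\ll\log X$. For $P,P'\in\mathcal{S}_v(X)$ we have
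$$|\Omega(P)-\Omega(P')|\ll\exp(-c_0X^{1/3}).$$
A non-zero difference would be at least $\exp(-O(X^{4\delta}\log X))$ by Liouville's inequality. Since $\delta<1/12$, the function $\Omega$ is constant on $\mathcal{S}_v(X)$ for large $X$. By Lemma \ref{axs} it is a non-constant analytic function, so it takes each value a bounded number of times on a small disc around $O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm}]
The case $\deg x\neq\deg y$ was settled in Section 2. Otherwise, choose $\delta$ so small that Proposition \ref{nontor} or Proposition \ref{tor} applies to every $v\in\Sigma$. Let $X$ be large. By Proposition \ref{loc}, every small point with level in $[X,X^2]$ has a conjugate over $k$ in one of the sets $\mathcal{S}_v(X)$. So the number of orbits is at most $\sum_{v\in\Sigma}\#\mathcal{S}_v(X)\ll1$. The remaining values of $X$ involve only finitely many levels, and each intersection $\Ccal\cap Y_0(N)$ is finite.
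\end{proof}

\begin{proof}[Proof of Corollary \ref{mcor}]
Let $\mathcal{E}$ be the set of levels of small points. By Theorem \ref{mthm}, each interval $[2^{2^i},2^{2^{i+1}}]$ contains at most $c$ elements of $\mathcal{E}$. Hence $\mathcal{E}$ has $O(\log\log X)$ elements up to $X$. If $N\notin\mathcal{E}$, then $d(P)>N^\delta$ by definition, and the height bound follows from Lemma \ref{hts}.
\end{proof}

\begin{appendices}
\section{Heights of Bases}

We keep the word \textit{controlled} and the symbol $\varepsilon_v$ from the proof of Theorem \ref{gcd}. The exponents in the conclusions depend only on the exponents in the hypotheses and on the fixed data.

\begin{lem}\label{lin}
Consider a homogeneous linear system over $\Qb$ with controlled coefficients and at most $M^{O(1)}$ unknowns. Its solution space has a basis with controlled coordinates. Given at most $M^{O(1)}$ proper subspaces of the solution space, there is a controlled solution outside all of them.
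\end{lem}

\begin{proof}
By Cramer's rule there is a basis whose non-zero coordinates are, up to sign, minors of the matrix. These are controlled. Given $n$ proper subspaces, choose for each a non-zero linear form vanishing on it. The product of these forms has degree $n$. It is therefore non-zero at some combination of the basis with coefficients in $\{0,\dots,n\}$.
\end{proof}

\begin{lem}\label{basis}
For every integer $n$, the space $L(H-nD)$ has a basis represented by polynomials $g(z)$ with the following properties. If $|n|\leq M^{O(1)}$, then each $g$ is controlled, and
$$|g(P)\xi^n|_v\leq e^{\varepsilon_v}\,\|\xi\|_{P,v}^n\,\max\{1,|z(P)|_v\}$$
for all $P\in U(\Qb)$, all $\xi\in\Qb^\times$ and all places $v$.
\end{lem}

\begin{proof}
Let $n\geq0$, and put $z_0=1$ and $L_n=L(H+n(f_2)_\infty)$. The divisor $H-(f_2)_\infty$ is non-special by the choice of $\deg H$. So the base-point-free pencil trick gives $L_n=L_{n-1}+f_2L_{n-1}$ for $n\geq1$. Hence $L_n$ is spanned by the functions $f_2^iz_j$ with $0\leq i\leq n$ and $0\leq j\leq l$.

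Comparing orders at each point, we see that $g\in L(H-nD)$ if and only if both $g$ and $f_1^ng$ belong to $L_n$. The elements of $L(H-nD)$ are thus the functions $g=\sum\alpha_{ij}f_2^iz_j$ that come from solutions of
$$f_1^n\sum\alpha_{ij}f_2^iz_j=\sum\beta_{ij}f_2^iz_j.$$
The difference of the two sides has $O(n+1)$ poles, so it suffices to impose this equation at $O(n+1)$ points of $U$. We choose points at which $z_1$ takes integer values of size $O(n+1)$. They have height $O(\log(n+2))$. Lemma \ref{lin} now gives a basis of $L(H-nD)$ with controlled $\alpha_{ij}$ and $\beta_{ij}$. Its elements are controlled polynomials in $z$, since $f_2$ is a fixed polynomial in $z$. The expressions for $g$ and $f_1^ng$ give
$$|g(P)|_v\max\{1,|f_1(P)|_v\}^n\leq e^{\varepsilon_v}\max\{1,|f_2(P)|_v\}^n\max\{1,|z(P)|_v\},$$
which is the required inequality. For $n<0$ we exchange $f_1$ and $f_2$.
\end{proof}
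\end{appendices}

\end{document}
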